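\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Random walk on random walks: general rules and the critical density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a walker on $\Z$ whose bounded jumps are governed by an arbitrary local function of a Poisson system of independent random walks. For nearest-neighbour jumps, and for uniformly elliptic jumps of any range, we prove that at every density the walker is either recurrent or ballistic, and that ballisticity is stable under perturbations. No monotonicity is assumed. For the usual two-parameter model this gives recurrence at the critical density. We also locate that density near the impermeable case: it is of the order of the square root of the permeability. The proofs rest on two decoupling inequalities that hold at a fixed density and at the diffusive scale.
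\end{abstract}

\section{Introduction and main results}

In one dimension, a random walk in a static random environment can escape to infinity at zero speed \cite{Sol}. Whether this remains possible on a slowly mixing particle system is one of the questions behind the works \cite{HHSST,high,low}, which prove ballistic behaviour at high and at low density for a walker driven by independent random walks. Here we answer it at every density and for a general class of walkers. We also locate the transition between the two regimes found in \cite{low}.

We first describe the environment. Fix $\rho>0$ and $q_0\in[0,1)$, and place independent Poisson($\rho$) numbers of \emph{particles} on the sites of $\Z$ at time $0$. Forwards and backwards in time, each particle performs an independent random walk which pauses with probability $q_0$ and otherwise jumps to a uniformly chosen neighbour. Let $N(x,t)$ be the number of particles at $(x,t)\in\Z^2$.

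To define the walker, fix integers $r\ge1$, $\ell\ge0$ and a \emph{rule} $\alpha$, that is, a map from $\Z_+^{2\ell+1}$ to the probability vectors on $\{-r,\dots,r\}$. Put
\[
\omega_{x,t}=\alpha\big(N(x-\ell,t),\dots,N(x+\ell,t)\big).
\]
Given $N$, the walker $X$ starts at $0$ and jumps from $x$ at time $t$ to $x+z$ with probability $\omega_{x,t}(z)$. We write $\P$ for the joint law of $N$ and $X$. Our assumption on the rule is that
\begin{equation}\label{e:ass}
\text{all jumps are }\pm1,\quad\text{or}\quad \kappa:=\inf_{\xi}\min_{|z|\le r}\alpha(\xi)(z)>0 .
\end{equation}
The \emph{two-parameter model} of \cite{HHSST,low} has jumps $\pm1$. It steps to the right with probability $p_\circ$ from an empty site and with probability $p_\bullet$ from an occupied one.

We use the ballisticity condition of \cite{low}, with exponent $3/2$.

\begin{definition}
The walker is \emph{ballistic to the right} if there exist $v_\star,c_1,c_2>0$ such that
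\begin{equation}\label{e:bal}
\P\big(\exists\, n\in\N\colon X_n<v_\star n-L\big)\le c_1\exp\{-c_2(\log L)^{3/2}\}\qquad\forall\,L\in\N .
\end{equation}
It is \emph{ballistic to the left} if $-X$ is ballistic to the right. It is \emph{recurrent} if almost surely it visits some site infinitely often.
\end{definition}

If all allowed jumps have probabilities bounded away from zero, a recurrent walker visits every site infinitely often. Our first result excludes transience with zero speed.

\begin{theorem}\label{t:main}
Assume \eqref{e:ass}. For every $\rho>0$ and $q_0\in[0,1)$, the walker is ballistic to the right, ballistic to the left, or recurrent. Each of the first two properties persists under sufficiently small changes of $\rho$ and, in the uniform norm, of $\alpha$.
\end{theorem}

For the two-parameter model this determines the behaviour at the transition.

\begin{theorem}\label{t:critical}
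Let $0\le p_\bullet<p_\circ\le1$. There exist $0\le\rho_-\le\rho_+\le\infty$ such that the walker is ballistic to the right for $\rho<\rho_-$, ballistic to the left for $\rho>\rho_+$, and recurrent for $\rho_-\le\rho\le\rho_+$. If $p_\bullet<\frac12<p_\circ$ and $p_\bullet+q_0>0$, then $0<\rho_-\le\rho_+<\infty$.
\end{theorem}

When $q_0>0$ and $0<p_\bullet<p_\circ<1$, it is known that $X_n/n$ has a deterministic limit for all but at most one density, and that this limit is strictly monotone in $\rho$ \cite{HKT,CKR,CP}. In that case $\rho_-=\rho_+$. Thus, if moreover $p_\bullet<\frac12<p_\circ$, there is exactly one critical density, and the walker is recurrent there.

If $p_\bullet=q_0=0$, the walker cannot pass a particle that it meets from the left, and the system is called \emph{impermeable} in \cite{low}. We measure the permeability by
\[
\eps:=p_\bullet+q_0 .
\]
Theorem~1 of \cite{low} states that, if $p_\bullet\le\frac12<p_\circ$ and $\eps>0$, the walker is ballistic to the right for small $\rho$. Theorem~2 there states that, for $q_0=0$ and fixed $\rho$, it moves linearly to the left when $p_\bullet$ is small. Our third result says where one regime gives way to the other.

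\begin{theorem}\label{t:sqrt}
Fix $p_\circ\in(\frac12,1]$. There exist $0<c<C<\infty$ such that, for all sufficiently small $\eps$,
\[
c\sqrt{\eps}\;\le\;\rho_-\;\le\;\rho_+\;\le\;C\sqrt{\eps}.
\]
\end{theorem}

We make some comments on these statements.

\medskip\noindent{\bf 1.} In the two-parameter model with $0<p_\bullet<p_\circ<1$, Theorem~3 of \cite{low} shows that ballisticity implies a strong law of large numbers with non-zero speed and a functional central limit theorem. By Theorem~\ref{t:main}, both hold whenever the walker is not recurrent.

\medskip\noindent{\bf 2.} The usual way to decouple this environment is sprinkling, which raises the density slightly. It needs a monotone rule, and it cannot be afforded at a critical density. We use instead the inequalities of Proposition~\ref{p:dec}, which keep the density fixed and do not deteriorate with the scale. With them, a renormalization can start from transience alone, without any rate.

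\medskip\noindent{\bf 3.} The exponent in Theorem~\ref{t:sqrt} compares two times. The walker needs a time of order $1/\eps$ to get past a particle, while neighbouring particles meet after a time of order $\rho^{-2}$.

\medskip\noindent{\bf 4.} We do not determine the size of the fluctuations at the critical density, which we regard as the main remaining problem (see \cite{AT,Huv} for predictions). We prove nothing in higher dimensions, and the equality $\rho_-=\rho_+$ is only quoted, in the range given above.

\medskip
Section~\ref{s:con} introduces the quantities to be renormalized and states the decoupling inequalities. Section~\ref{s:ren} proves a finite-size criterion and reduces Theorems~\ref{t:main}--\ref{t:sqrt} to two triggering statements. These are proved in Section~\ref{s:trig}, and the decoupling inequalities in Section~\ref{s:dec}.

\subsection{Connections to the literature}

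The closest earlier results concern the two-parameter model, on the present environment and on the symmetric exclusion process. Hil\'ario, Kious and Teixeira \cite{HKT} obtained a law of large numbers outside two densities. Conchon-Kerjan, Kious and Rodriguez \cite{CKR} showed that these densities coincide and asked whether the walker is recurrent there. They obtained recurrence at the symmetric point of the exclusion model; the Poisson system has no such symmetry. Drifted particles are treated in \cite{CP}. All these arguments use monotonicity in the density and nearest-neighbour jumps. A zero-one law for transience of nearest-neighbour walkers is due to Orenshtein and dos Santos \cite{OS}. For uniformly elliptic i.i.d.\ static environments in dimension at least two, the implication from directional transience to ballisticity is the subject of the recent preprint \cite{OAI}.

Several of our tools have precedents. The last stage of the renormalization (Section~\ref{ss:linear}) is of the kind used in \cite{BHT,HKT}. Replacing the ordering of paths by a coupling at crossings is an idea of Allasia \cite{All}. The dyadic splitting in Lemma~\ref{l:aval} is modelled on the classical tightness criterion for processes with jumps \cite{Bil}. Section~\ref{s:dec} uses the maximal correlation argument of \cite{DKS} and the Charlier--Parseval identity of \cite{ZH}.

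\section{Construction}\label{s:con}

For a field $\omega$ of probability vectors on $\{-r,\dots,r\}$, let $P_\omega^{y,s}$ be the law of the walker $(X_t)_{t\ge s}$ started from $y$ at time $s$. A random variable is \emph{determined by} $V\subset\mathbb R^2$ if it is a function of $(\omega_{x,t})_{(x,t)\in V\cap\Z^2}$.

The law of $\omega$ is invariant under translations of $\Z^2$. It is ergodic under the shift by $(2,0)$, being a factor of the i.i.d.\ families of trajectories attached to the sites at time $0$. The process $t\mapsto N(\cdot,t)$ is a reversible Markov chain, and $-X$ is a walker of the same kind as $X$, with the mirrored rule. If the jumps are $\pm1$, walkers started simultaneously from sites of equal parity can be coupled so that they stay ordered. In the two-parameter model with $p_\bullet<p_\circ$, adding particles moves the walker to the left in this coupling \cite[Section~2]{low}.

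For $W>0$, $\tau\in\N$ and $x,s\in\Z$, we measure the failure to advance and the risk of backtracking by
\begin{align*}
F_{x,s}(W,\tau)&=\max_{x\le y<x+W}P_\omega^{y,s}\big(X_{s+\tau}<y+W\big),\\
B_{x,s}(W,\tau)&=\sup_{y\ge x}P_\omega^{y,s}\big(X_t\le x-W\text{ for some }t\le s+\tau\big).
\end{align*}
We also allow $\tau=\infty$ in $B$. A path \emph{crosses} an open interval $I=(x,x')$ if it visits $[x',\infty)$ and later $(-\infty,x]$. Put
\[
A_{I,s}(\tau)=\sup P_{\omega'}^{y,u}\big(X_t\le x\text{ for some }t\le s+\tau\big),
\]
where the supremum runs over $y\ge x'$, $u\in[s,s+\tau]$, and all fields $\omega'$ that agree with $\omega$ on $I\times[s,s+\tau)$. This variable is determined by $I\times[s,s+\tau)$. By the strong Markov property it bounds, in any such $\omega'$, the conditional probability of crossing $I$ during $[s,s+\tau]$ given the path up to time $s$. Finally, let
\[
f(W,\tau)=\E F_{0,0}(W,\tau),\qquad b(W,\tau)=\E B_{0,0}(W,\tau),\qquad a(W,\tau)=\sup_{|I|=W}\E A_{I,0}(\tau).
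\]
The function $f$ is non-decreasing in $W$. The functions $a$ and $b$ are non-increasing in $W$ and non-decreasing in $\tau$. Moreover $b\le a$, and $a(W,\tau)=0$ for $W>r\tau$.

The following proposition contains all the mixing that we need. Its constants depend only on $r$, $\ell$ and an upper bound, smaller than $1$, for $q_0$. In particular they do not depend on $\rho$ or $\alpha$.

\begin{proposition}\label{p:dec}
There exist $c,C>0$ and $M_0\in\N$ such that the following hold for random variables $G_1,G_2$ with values in $[0,1]$.

{\rm (a)} Let $I_1,I_2$ be half-lines at distance at least $D>0$. If $G_1$ is determined by $I_1\times[s-\tau,s)$ and $G_2$ by $I_2\times[s,s+\tau)$, then
\begin{equation}\label{e:H}
\E[G_1G_2]\le\E G_1\,\E G_2+Ce^{-cD/\sqrt\tau}.
\end{equation}

{\rm (b)} Let $\Lambda\in\N$ with $\rho\Lambda\ge1$, and let $t\ge s+M_0\Lambda^2$. If $G_1$ is determined by $\Z\times(-\infty,s)$, $G_2$ is determined by $[x-\Lambda,x+\Lambda]\times[t,t+\Lambda^2]$, and both have mean at most $p$, then
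\begin{equation}\label{e:V}
\E[G_1G_2]\le3p^{5/4}+e^{-\rho\Lambda}.
\end{equation}
\end{proposition}

\section{Renormalization: proof of Theorems~\ref{t:main}--\ref{t:sqrt}}\label{s:ren}

Given a parameter $R_0$, put $\psi(R)=\exp\{-20(R/R_0)^{1/3}\}$ and consider the property
\[
(\mathrm A_T)\qquad\qquad a(R\sqrt T,T)\le\psi(R)\quad\text{for all }R\ge R_0 .
\]
We also set
\[
\delta_*=e^{-40},\qquad K_k=2^k,\qquad n_k=K_k^8,\qquad \pi_k=\exp\{-K_k^{1/4}\}.
\]
Below we fix a constant $R_*$ and a function $k_*$, which depend on the same data as the constants of Proposition~\ref{p:dec}. Call $(R_0,k,\tau)$ \emph{admissible} if $R_0\ge R_*$, $k=k_*(R_0)$, and $\tau$ is a power of $4$ with $\rho\sqrt\tau\ge1$. The finite-size criterion reads as follows. It does not require \eqref{e:ass}.

\begin{theorem}\label{t:crit}
The walker is ballistic to the right if, for some admissible triple,
\begin{equation}\label{e:FS}
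(\mathrm A_\tau)\text{ holds},\qquad b(R_0\sqrt\tau/8,\,n_k\tau)\le\delta_*,\qquad f(\sqrt\tau,\tau)\le\pi_k .
\end{equation}
\end{theorem}

It is triggered by the next two results, which are proved in Section~\ref{s:trig}.

\begin{theorem}\label{t:trig1}
Assume \eqref{e:ass} and $\P(X_n\to\infty)>0$. Then there is an admissible triple with
\begin{equation}\label{e:open}
\rho\sqrt\tau>1,\qquad b(R_0/8,\,n_k\tau)<\delta_*,\qquad f(\sqrt\tau,\tau)<\pi_k .
\end{equation}
\end{theorem}

\begin{theorem}\label{t:trig2}
Consider the two-parameter model with $p_\circ>\frac12$ fixed and $p_\bullet,q_0\le\frac12$. There exist $c,C>0$ such that \eqref{e:FS} holds, for some admissible triple, for $X$ if $\rho\le c\sqrt\eps$ and for $-X$ if $C\sqrt\eps\le\rho\le1$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We first note that \eqref{e:open} implies \eqref{e:FS}. Indeed, $(\mathrm A_1)$ holds because $R_*>r$, and Lemma~\ref{l:aval} below then gives $(\mathrm A_\tau)$. The second condition in \eqref{e:FS} follows by monotonicity.

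Hence the walker is ballistic to the right if $\P(X_n\to\infty)>0$, and to the left if $\P(X_n\to-\infty)>0$. If both probabilities vanish it is recurrent, since its jumps are bounded. The quantities $b$ and $f$ in \eqref{e:open} are expectations of bounded continuous functions of finitely many $\omega_{x,t}$. They are therefore continuous in $(\rho,\alpha)$, so \eqref{e:open} persists under small perturbations.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:critical} and \ref{t:sqrt}]
By Theorem~\ref{t:main} and monotonicity in the density, the two ballistic sets of densities are open intervals $(0,\rho_-)$ and $(\rho_+,\infty)$, possibly empty, and the remaining densities are recurrent. Theorem~\ref{t:sqrt} follows from Theorems~\ref{t:crit} and \ref{t:trig2}.

Suppose that $p_\bullet<\frac12<p_\circ$ and $\eps>0$. Then $\rho_->0$ by \cite[Theorem~1]{low}. That $\rho_+<\infty$ is the known high-density behaviour \cite{HHSST,high}, and can also be seen as follows. The homogeneous walk that steps right with probability $p_\bullet$ tends to $-\infty$, so its mirror image satisfies \eqref{e:open}. As $\rho\to\infty$, any fixed box is fully occupied with probability tending to one. Thus $-X$ satisfies \eqref{e:open} for large $\rho$.
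\end{proof}

The rest of this section proves Theorem~\ref{t:crit}.

\subsection{Three recursive inequalities}

The first lemma turns a weak bound on backtracking into a strong bound on long crossings. It also fixes $R_*$.

\begin{lemma}\label{l:aval}
There exists $R_*>\max(r,16)$ such that, for $R_0\ge R_*$ and even $T$, the conditions $(\mathrm A_{T/2})$ and $b(R_0\sqrt T/8,T/2)\le\delta_*$ imply $(\mathrm A_T)$.
\end{lemma}

\begin{proof}
Let $W=R\sqrt T$ with $R\ge R_0$, and let $I=(x_0,x_3)$ have length $W$. Put $x_1=x_0+W/8$ and $x_2=x_0+7W/8$. Take a field $\omega'$ and a starting point as in the definition of $A_{I,0}(T)$. If the walker reaches $(-\infty,x_0]$ by time $T$, then one of the following occurs:
\begin{enumerate}
\item[(i)] it crosses $(x_1,x_3)$ during $[0,T/2]$;
\item[(ii)] it crosses $(x_0,x_2)$ during $[T/2,T]$;
\item[(iii)] it lies in $(x_1,x_2)$ at time $T/2$, and then reaches $(-\infty,x_0]$ without visiting $[x_2,\infty)$.
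\end{enumerate}
In case (iii), the last part of the path only sees $\omega$. So (iii) has probability at most $B_{\lfloor x_1\rfloor+1,T/2}(W/8,T/2)$. By the Markov property, it also has probability at most
\[
A_{(x_2,x_3),0}(T/2)\;A_{(x_0,x_1),T/2}(T/2).
\]
Taking expectations and using \eqref{e:H}, we get
\begin{equation}\label{e:split}
a(W,T)\le2a\big(\tfrac78W,\tfrac T2\big)+\min\Big\{b\big(\tfrac W8,\tfrac T2\big),\;a\big(\tfrac W8,\tfrac T2\big)^2+Ce^{-cR}\Big\}.
\end{equation}
The first term is at most $2\psi(7\sqrt2R/8)\le\psi(R)/2$, because $(7\sqrt2/8)^{1/3}>1.07$ and $e^{-1.4}<\frac14$. If $R\le6R_0$, the minimum is at most $\delta_*\le\psi(6R_0)/2\le\psi(R)/2$. If $R>6R_0$, then $\sqrt2/8>1/6$ gives
\[
a(W/8,T/2)^2\le\psi(R/6)^2\le\psi(R)^{1.1}\le\psi(R)/4 .
\]
Finally, $Ce^{-cR}\le\psi(R)/4$ for all $R\ge R_0$ if $R_*$ is large.
\end{proof}

The second lemma passes from one scale to the next.

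\begin{lemma}\label{l:step}
Let $\tau,W,D,\Lambda,M,n$ be positive integers with $n$ even and
\[
W\le D\le\Lambda,\quad 4W\le\Lambda,\quad \tau\le\Lambda^2,\quad \rho\Lambda\ge1,\quad (M-1)\tau\ge M_0\Lambda^2,\quad nW\ge6MD .
\]
Then
\[
f(nW/2,n\tau)\le16n^4\big(3f(W,\tau)^{5/4}+e^{-\rho\Lambda}\big)+4n^2\big(b(D,\tau)+a(\Lambda/2,\tau)\big).
\]
\end{lemma}

\begin{proof}
Start the walker at time $0$ from $y\in[0,nW/2)$. Block $i$ is the time interval $[i\tau,(i+1)\tau]$, for $0\le i<n$. It has \emph{type} $j\in[-n,2n)$ if $X_{i\tau}\in[jW,(j+1)W)$, and type $2n$ if $X_{i\tau}\ge2nW$. There are at most $4n^2$ pairs $(i,j)$.

A block of type $j$ is \emph{exceptional} if, during it, the walker visits $(-\infty,jW-D]$ or crosses $(jW+\Lambda/2,jW+\Lambda)$. Given the earlier path, this has probability at most a variable $E_{i,j}$ with mean at most $b(D,\tau)+a(\Lambda/2,\tau)$.

A block of type $j<2n$ is \emph{slow} if the walker stays in $[jW-\Lambda,jW+\Lambda]$ and advances by less than $W$. Let $G_{i,j}$ be the maximum, over the starting points of that type, of the probability of this event. Then $\E G_{i,j}\le f(W,\tau)$, and $G_{i,j}$ is determined by $[jW-\Lambda,jW+\Lambda]\times[i\tau,(i+1)\tau)$.

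Consider a block that is not exceptional. If it has type $j<2n$, the walker loses less than $2D$. If it is also not slow, the walker gains at least $W$: when it leaves the window $[jW-\Lambda,jW+\Lambda]$, it does so on the right and ends beyond $jW+\Lambda/2\ge(j+2)W$. If the block has type $2n$, the walker ends beyond $2nW-D$.

Suppose that no block is exceptional and that the indices of any two slow blocks differ by less than $M$. Then at most $M$ blocks are slow. By induction $X_{i\tau}\ge-2MD\ge-nW$, so every block has a type. If type $2n$ never occurs, then $X_{n\tau}-y\ge nW-3MD\ge nW/2$. Otherwise $X_{n\tau}\ge2nW-3MD\ge y+nW/2$. By the Markov property we conclude that
\[
F_{0,0}(nW/2,n\tau)\le\sum_{i'\ge i+M}\ \sum_{j,j'}G_{i,j}G_{i',j'}+\sum_{i,j}E_{i,j}.
\]
Take expectations and apply \eqref{e:V} with $s=(i+1)\tau$ and $t=i'\tau$.
\end{proof}

The third lemma recovers the input of Lemma~\ref{l:aval} at longer times.

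\begin{lemma}\label{l:hold}
If $W,D,m\in\N$ and $W$ divides $D$, then
\[
b(2D,m\tau)\le m\big((D/W)f(W,\tau)+2a(D,\tau)\big).
\]
\end{lemma}

\begin{proof}
Start from $y\ge0$. Suppose that in none of the $m$ blocks does the walker cross $(-D,0)$, cross $(-2D,-D)$, or start in $[-D,0)$ and advance by less than $W$. By induction it is in $[-D,\infty)$ at the start of every block, so it never reaches $-2D$. A union bound, uniform in $y$, gives the claim.
\end{proof}

\subsection{Diffusive scales}

Given $R_0$, choose $k_*(R_0)$ so large that, for all $k\ge k_*(R_0)$, we have $K_k\ge\max(2R_0,12M_0)$ and
\begin{gather}
\Delta_k:=16n_k^4\big(3\pi_k^{5/4}+e^{-K_k}\big)+8n_k^2\,\psi(K_k/2)\le\pi_{k+1}\le\pi_k/4,\label{e:k1}\\
n_kn_{k+1}\big(K_k\pi_k+2\psi(K_k)\big)\le\delta_* .\label{e:k2}
\end{gather}
This is possible because $2^{1/4}<5/4$ and $1/4<1/3$.

Assume \eqref{e:FS}. Put $\tau_{k_*}=\tau$ and $\tau_{k+1}=n_k\tau_k$. We claim that, for all $k\ge k_*$,
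\begin{equation}\label{e:ind}
f(\sqrt{\tau_k},\tau_k)\le\pi_k,\qquad\text{and}\qquad(\mathrm A_{\tau_k}),\ (\mathrm A_{\tau_{k+1}})\text{ hold}.
\end{equation}
For $k=k_*$ this follows from \eqref{e:FS} and Lemma~\ref{l:aval}. Suppose that it holds for $k$. Apply Lemma~\ref{l:step} at time scale $\tau_k$ with
\[
W=\sqrt{\tau_k},\qquad D=\Lambda=K_k\sqrt{\tau_k},\qquad M=2M_0K_k^2,\qquad n=n_k .
\]
Since $\sqrt{\tau_{k+1}}\le n_kW/2$, it gives $f(\sqrt{\tau_{k+1}},\tau_{k+1})\le\Delta_k\le\pi_{k+1}$. Lemma~\ref{l:hold} and \eqref{e:k2} give $b(2D,\tau_{k+2})\le\delta_*$. As $2D\le R_0\sqrt{\tau_{k+1}}/8$, Lemma~\ref{l:aval} applies to every power of two $T\in(\tau_{k+1},\tau_{k+2}]$ and yields $(\mathrm A_{\tau_{k+2}})$. This proves \eqref{e:ind}.

From here to the end of the section, constants may depend on all parameters. We deduce that
\begin{equation}\label{e:near}
\P\big(X_t<t^{19/20}\big)\le\exp\{-(\log t)^2\}\qquad\text{for all large }t .
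\end{equation}
Choose $k$ with $\tau_k\le t^{1/20}<\tau_{k+1}$. Since $\log\tau_{k+1}\le Ck^2$, we have $\pi_k\le\exp\{-(\log t)^3\}$ for large $t$. Outside an event of probability at most $t(2rt+1)\pi_k$, the walker gains at least $\sqrt{\tau_k}$ in each block of length $\tau_k$ up to time $t$. Then $X_t\ge(t/\tau_k-1)\sqrt{\tau_k}-r\tau_k\ge t^{19/20}$.

\subsection{Linear speed}\label{ss:linear}

For a large integer $t_0$, define
\[
m_j=\lfloor t_j^{1/4}\rfloor,\qquad t_{j+1}=m_jt_j,\qquad v_0=t_0^{-1/20},\qquad v_{j+1}=v_j-5rt_j^{-1/8}.
\]
If $t_0$ is large, then $v_j\ge v_0/2$ for all $j$. We show that
\begin{equation}\label{e:fj}
f_j:=\P(X_{t_j}<v_jt_j)\le\exp\{-(\log t_j)^{3/2}\}.
\end{equation}
For $j=0$ this follows from \eqref{e:near}. Assume it for $j$, and write $t=t_j$, $m=m_j$ and $m'=\lceil\sqrt m\,\rceil$. Call block $i<m$ \emph{poor} if $X_{(i+1)t}-X_{it}<v_jt$. If the indices of any two poor blocks differ by less than $m'$, then $X_{mt}\ge(m-m')v_jt-m'rt\ge v_{j+1}mt$.

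For $i'-i\ge m'$ we have $((i'-i)t)^{19/20}\ge4rt$. By \eqref{e:near} and a union bound over $i,i'$ and $X_{it}$, all such pairs satisfy $X_{i't}-X_{it}\ge4rt$, except with probability $t^3e^{-(\log t)^2}$. The probability under $P_\omega^{x,it}$ that block $i$ is poor has mean $f_j$ and is determined by $[x-rt,x+rt]\times[it,(i+1)t)$. For starting points at distance at least $4rt$, we apply \eqref{e:H} with $D=2t$ and $\tau=mt$. Summing over the indices and starting points gives
\[
f_{j+1}\le t^4\Big(f_j^2+Ce^{-ct^{3/8}}+e^{-(\log t)^2}\Big).
\]
Since $t_{j+1}\le t^{5/4}$ and $(5/4)^{3/2}<2$, this proves \eqref{e:fj} when $t_0$ is large.

Given a large $s$, choose $j$ with $t_{j+1}\le s<t_{j+2}$, so that $t_j\ge s^{16/25}$. Except with probability $s(2rs+1)f_j$, no block of length $t_j$ before time $s$ is poor. In that case $X_s\ge\frac12v_0(s-t_j)-rt_j\ge v_\star s$, where $v_\star=v_0/4$. Hence $\P(X_s<v_\star s)\le C\exp\{-c(\log s)^{3/2}\}$. The event $X_s<v_\star s-L$ requires $s>L/(r+1)$, and summing over such $s$ gives \eqref{e:bal}. Theorem~\ref{t:crit} is proved. \qed

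\section{Triggering: proof of Theorems~\ref{t:trig1}--\ref{t:trig2}}\label{s:trig}

\subsection{Transient walkers}

Transience concerns a typical starting point, while $b$ involves the worst one. The next lemma bridges this gap. It is the only place in the proof of Theorem~\ref{t:main} where \eqref{e:ass} is used.

\begin{lemma}\label{l:barrier}
Assume \eqref{e:ass} and $\P(X_n\to\infty)>0$. Then $\P(X_n\to\infty)=1$, and $b(W,\infty)\to0$ as $W\to\infty$.
\end{lemma}

\begin{proof}
Set $\kappa=1$ if the jumps are $\pm1$. Fix $\eta>0$, choose $m$ with $(1-\kappa)^m\le\eta$, and put $\delta=\eta/m$. Let $u(x,t)=P_\omega^{x,t}(X\to\infty)$. By L\'evy's zero-one law, $u(X_t,t)\to1$ on $\{X\to\infty\}$. By stationarity, $u(0,0)>1-\delta/2$ with positive probability. Hence there is a $w$ such that
\[
P_\omega^{x,0}\big(X\to\infty,\ X_t>x-w\ \ \forall\,t\big)\ge1-\delta
\]
holds with positive probability. Call $x$ a \emph{gate} if it holds. By ergodicity, for large $W$ the interval $[-W+w,0]$ contains $m$ gates of each parity with probability at least $1-\eta$. Fix such an $\omega$ and a site $y\ge0$. Say that a path \emph{succeeds} if it tends to $\infty$ and stays above $-W$.

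Run independent walkers in $\omega$: a walker $Z$ from $y$, and walkers $Y^1,\dots,Y^m$ from $m$ gates with the parity of $y$. Let $X$ follow $Z$ until $Z$ first meets one of the $Y^i$, and follow that walker afterwards. Then $X$ has law $P_\omega^{y,0}$. All the $Y^i$ succeed with probability at least $1-\eta$. If they do and $X$ does not, then every $Y^i$ gets strictly to the right of $Z$ without having met it.

Given $Z$, these $m$ events are independent, and we claim that each has probability at most $1-\kappa$. For jumps $\pm1$ they are impossible by parity. Otherwise, $Y^i_t<Z_t$ and $Y^i_{t+1}>Z_{t+1}$ imply $|Z_{t+1}-Y^i_t|\le r$. At the first time $t$ when the last inequality holds, $Y^i$ jumps onto $Z_{t+1}$ with probability at least $\kappa$. This proves the claim.

So $X$ succeeds with probability at least $1-2\eta$, for every $y\ge0$. Therefore $b(W,\infty)\le3\eta$ and $\P(X_n\to\infty)\ge1-3\eta$.
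\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:trig1}]
By Lemma~\ref{l:barrier}, choose $R_0\ge R_*$ with $b(R_0/8,\infty)<\delta_*$. By Lemma~\ref{l:aval}, $(\mathrm A_T)$ holds for all powers of two. Let $k=k_*(R_0)$, and choose an integer $W$ with $4n_k^2\,b(W,\infty)\le\pi_k/4$. Since $X_n\to\infty$ almost surely, there is a power of four $\tau$ with $\sqrt\tau>\max(W,1/\rho)$ and $f(W,\tau)\le\pi_k/2$.

As long as $W<\sqrt\tau$, apply Lemma~\ref{l:step} with $D=W$, $\Lambda=K_k\sqrt\tau$, $M=2M_0K_k^2$ and $n=n_k$. By \eqref{e:k1},
\[
f(n_kW/2,\,n_k\tau)\le\Delta_k+\pi_k/4\le\pi_k/2 .
\]
We may thus replace $(W,\tau)$ by $(n_kW/2,n_k\tau)$ and repeat. Each step multiplies $W/\sqrt\tau$ by $\sqrt{n_k}/2>1$. After finitely many steps $W\ge\sqrt\tau$, and then $f(\sqrt\tau,\tau)\le\pi_k/2$.
\end{proof}

\subsection{Nearly impermeable systems}

We now prove Theorem~\ref{t:trig2}. Since $r=1$, $\ell=0$ and $q_0\le\frac12$, the constant $R_*$ and the function $k_*$ are absolute.

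\subsubsection{Densities above $C\sqrt\eps$}

Here $a$, $b$ and $f$ refer to $-X$, so they concern motion of $X$ to the right. Call a step to the right from an occupied site a \emph{leak}. Each step is a leak with conditional probability at most $p_\bullet$. If a particle does not pause, has the parity of the walker and is weakly to its right, the walker can overtake it only by a leak.

Suppose that $\rho\sqrt\tau\ge1$, $\tau\ge16$ and $\eps\tau\le\frac12$. An interval of length $R\sqrt\tau$ contains $\lfloor R/4\rfloor$ disjoint open intervals of length $4\sqrt\tau$. Call one of them \emph{blocked} if two particles of opposite parity stay inside it without pausing during $[0,\tau]$. These events are independent, and their probabilities are at least an absolute constant $c>0$. Traversing a blocked interval from left to right requires a leak inside it. If $J$ intervals are blocked, traversing all of them by time $\tau$ has probability at most $(p_\bullet\tau)^J\le2^{-J}$, whatever the field outside. Hence
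\[
a(R\sqrt\tau,\tau)\le\E\,2^{-J}\le(1-c/2)^{\lfloor R/4\rfloor},
\]
and $(\mathrm A_\tau)$ holds for an absolute constant $R_0\ge R_*$. Fix this $R_0$, and let $k=k_*(R_0)$ and $n=n_k$.

Let $H$ be a large constant. For $\rho\le1$, choose the power of four $\tau$ with $\rho\sqrt\tau\in[H,2H)$, and assume that $\eps n\tau\le\frac12$. Consider the particles that start in $[0,\sqrt\tau]$, do not pause and stay below $2\sqrt\tau$ up to time $n\tau$, and lie below $-2\sqrt\tau$ at time $\tau$. The number of them with a given parity is Poisson. By Donsker's theorem its mean is at least $c_nH$, where $c_n>0$ depends only on $n$. In the absence of leaks, a walker started from any $y\le0$ stays weakly to the left of each such particle of its own parity. Since $R_0>16$,
\[
\max\big\{b(R_0\sqrt\tau/8,n\tau),\ f(\sqrt\tau,\tau)\big\}\le2e^{-c_nH}+\eps n\tau\le2e^{-c_nH}+4nH^2\eps\rho^{-2}.
\]
Choosing first $H$ and then $C$ large, we obtain \eqref{e:FS} whenever $C\sqrt\eps\le\rho\le1$.

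\subsubsection{Densities below $c\sqrt\eps$}

Constants may now depend on $p_\circ$. We first show that, for all large $T$ with $\rho\sqrt T\le2$,
\begin{equation}\label{e:vac}
a(R\sqrt T,T)\le Ce^{-c\sqrt R}\qquad\text{for all }R\ge1 .
\end{equation}
Divide an interval of length $R\sqrt T$ into $\lfloor\sqrt R\rfloor$ equal segments, and mark a central interval of length $\sqrt T$ in each. The number of particles visiting a given marked interval during $[0,T]$ is Poisson with mean at most $C$. Those that start outside its segment contribute at most $Ce^{-c\sqrt R}$ to this mean. So, outside an event of probability $Ce^{-c\sqrt R}$, the number $J$ of unvisited marked intervals is bounded below by a binomial variable with parameters $\lfloor\sqrt R\rfloor$ and $c$. An unvisited interval is crossed by time $T$ with probability at most $T((1-p_\circ)/p_\circ)^{\sqrt T-2}\le\frac12$. Thus $A\le2^{-J}$, and \eqref{e:vac} follows.

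Let $\tau$ be the power of four with $\rho\sqrt\tau\in[1,2)$. As $\rho/\sqrt\eps\to0$, both $\tau$ and $\eps\tau$ tend to infinity. By \eqref{e:vac}, $(\mathrm A_\tau)$ holds for a fixed $R_0\ge R_*$. Let $k=k_*(R_0)$ and $n=n_k$.

Let $\theta$ be a negative power of four, and let $g$ be the probability that $X$ does not reach $3\sqrt\tau$ by time $\theta\tau$. Split time into blocks of length $\theta\tau$. Consider a block that starts in $[0,\infty)$, in which the walker visits $[3\sqrt\tau,\infty)$ and crosses neither $(2\sqrt\tau,3\sqrt\tau)$ nor $(-\sqrt\tau,0)$. In such a block it stays above $-\sqrt\tau$ and ends above $2\sqrt\tau$. By the ordering of paths, the starting points least likely to reach $3\sqrt\tau$ are $0$ and $1$. Hence
\[
\max\big\{b(\sqrt\tau,n\tau),\ f(\sqrt\tau,\tau)\big\}\le\frac{2n}{\theta}\big(g+a(\sqrt\tau,\theta\tau)\big)\le\frac{2n}{\theta}\big(g+Ce^{-c\theta^{-1/4}}\big).
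\]
To obtain \eqref{e:FS}, it therefore suffices to show that $g\to0$ as $\eps\tau\to\infty$, for each fixed $\theta$.

Fix a small $\delta>0$. For large $\tau$, with probability at least $1-C\delta$, the interval $[-\sqrt\tau,4\sqrt\tau]$ initially contains at most $1/\delta$ particles, at mutual distances larger than $4\delta\sqrt\tau$. Work on this event. Choose $\delta'\le\theta$ so small that, with probability at least $1-\delta$, up to time $\delta'\tau$ each of these particles stays within $\delta\sqrt\tau$ of its starting point and no other particle enters $[-\sqrt\tau/2,3\sqrt\tau]$. Let $\sigma$ be the first time at which one of the following happens:
\begin{enumerate}
\item[(i)] one of these two requirements on the particles fails;
\item[(ii)] $X$ completes a net move of $\delta\sqrt\tau$ to the left without meeting a particle on the way;
\item[(iii)] the time $\lfloor\delta'\tau\rfloor$ is reached;
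\item[(iv)] $X$ reaches $3\sqrt\tau$.
\end{enumerate}
Case (i) has probability at most $\delta$. Case (ii) has probability $o(1)$, because $p_\circ>\frac12$. The zones occupied by different particles are separated by gaps longer than $2\delta\sqrt\tau$. So before $\sigma$ the walker can neither reach $-\sqrt\tau/2$ nor travel from one particle to another on its left.

Whenever the walker sits on a particle, it gets strictly to the right of it within two steps with probability at least $c\eps$. Either it steps right while the particle steps left, or it steps left while the particle pauses and then the two swap places. After that, by its drift, it stays to the right of this particle until it meets another one with probability at least $c$. It then never returns to the first particle before $\sigma$. So the time $S$ spent on particles before $\sigma$ has mean at most $C/(\delta\eps)=o(\tau)$.

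Finally, $X_\sigma\ge(2p_\circ-1)\sigma-2S+\mathcal M$, where $\mathcal M$ is a stopped martingale with $\E\mathcal M^2\le\tau$. Since $X_\sigma\le3\sqrt\tau$, case (iii) has probability $o(1)$. Thus $\limsup g\le C\delta$, and $\delta$ was arbitrary. This completes the proof of Theorem~\ref{t:trig2}. \qed

\section{Decoupling: proof of Proposition~\ref{p:dec}}\label{s:dec}

In both parts we take $s=0$. Given $N(\cdot,0)$, the past and the future are independent. So $\E[G_1G_2]=\E[g_1g_2]$, where $g_i=\E[G_i\mid N(\cdot,0)]$.

\subsection{Horizontal decoupling}

Cut $\Z$ into two half-lines midway between $I_1$ and $I_2$. Let $g_i'$ be the conditional expectation of $g_i$ given the configuration at time $0$ on the side of $I_i$. Then $g_1'$ and $g_2'$ are independent, so
\[
\E[g_1g_2]\le\E G_1\,\E G_2+\|g_1-g_1'\|_2+\|g_2-g_2'\|_2 .
\]
By time reversal, it suffices to bound $u=g_2-g_2'$. Call the side of $I_2$ \emph{near} and the other side \emph{far}. Let $\beta$ be the largest probability that a particle from the far side comes within distance $\ell$ of $I_2$ by time $\tau$. Doob's inequality gives $\beta\le Ce^{-cD/\sqrt\tau}$. We may assume that $\beta>0$, and we put $n=\lfloor1/\beta\rfloor$.

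Give the far particles independent uniform colours in $\{1,\dots,n\}$. Since $n\beta\le1$, we can then sample their trajectories, independently given the colours, so that only particles of colour $1$ come within distance $\ell$ of $I_2$ by time $\tau$. Let $\mathcal F_j$ be generated by the near configuration and the far configuration of colour $j$, both at time $0$.

The colour classes are i.i.d., and $u$ has conditional mean zero given the near configuration. Hence the variables $\E[u\mid\mathcal F_j]$ are orthogonal and have equal norms. Bessel's inequality gives $\|\E[u\mid\mathcal F_1]\|_2^2\le\|u\|_2^2/n$. Given $\mathcal F_1$, the variable $G_2$ is independent of $N(\cdot,0)$. Therefore
\[
\|u\|_2^2=\E[uG_2]\le\|\E[u\mid\mathcal F_1]\|_2\le\|u\|_2/\sqrt n .
\]
So $\|u\|_2\le\sqrt{2\beta}$, which proves \eqref{e:H}.

\subsection{Vertical decoupling}

Enlarge the box that determines $G_2$ by $\ell$ on both sides. Let $h(x)$ be the probability that a particle at $(x,t)$ visits the enlarged box. Then $h$ has finite support, and $H:=\sum_xh(x)$ satisfies $2\Lambda\le H\le C\Lambda$. Let $\phi$ be the $t$-step transition function of a particle, and let $\phi^*=\max\phi\le C/\sqrt t$. Choose $M_0$ so that
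\begin{equation}\label{e:M0}
\phi^*H\le1/32 .
\end{equation}
In particular $\phi^*\le1/(64\Lambda)\le\rho$.

Let $\zeta(x)$ count the particles at $(x,t)$ that visit the enlarged box. The law $\nu$ of $\zeta$ is product Poisson with means $\mu_x=\rho h(x)$. The conditional expectation of $G_2$ given $\zeta$ and $N(\cdot,0)$ is a function of $\zeta$, with values in $[0,1]$ and $\nu$-mean at most $p$. Let $\mathcal R$ be the density with respect to $\nu$ of the law of $\zeta$ given $N(\cdot,0)$. By Cauchy--Schwarz,
\begin{equation}\label{e:CS}
g_2\le p^{1/2}\|\mathcal R\|_{L^2(\nu)} .
\end{equation}

\emph{The norm of $\mathcal R$.} Let $(y_i)$ be the positions of the particles at time $0$. For $x$ in the support of $h$, put
\[
k_i(x)=\phi(x-y_i)\sqrt{h(x)/\rho},\qquad V_x=\sum_i\phi(x-y_i)-\rho,\qquad m(x)=V_x\sqrt{h(x)/\rho}.
\]
Thus $m=\sum_ik_i-\sqrt\mu$, and only finitely many $k_i$ are non-zero. For a complex vector $z$,
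\[
\prod_x\big(1+z_x/\sqrt{\mu_x}\big)^{\zeta(x)}e^{-z_x\sqrt{\mu_x}}=\sum_{\mathbf n}C_{\mathbf n}(\zeta)\frac{z^{\mathbf n}}{\sqrt{\mathbf n!}},
\]
where the normalized Charlier polynomials $C_{\mathbf n}$ form an orthonormal basis of $L^2(\nu)$. The particles move independently, so the conditional expectation of the left-hand side given $N(\cdot,0)$ is
\[
\Phi(z)=e^{-z\cdot\sqrt\mu}\prod_i(1+z\cdot k_i).
\]
Let $Z$ have independent standard complex Gaussian coordinates, and write $E$ for its expectation. The monomials $Z^{\mathbf n}/\sqrt{\mathbf n!}$ are orthonormal, so Parseval's identity gives $\|\mathcal R\|_{L^2(\nu)}^2=E|\Phi(Z)|^2$. Let $\Gamma=\sum_ik_ik_i^{T}$. Using $|1+w|^2\le\exp(2\operatorname{Re}w+|w|^2)$ and Cauchy--Schwarz, we obtain, when $\operatorname{tr}\Gamma<\frac12$,
\begin{equation}\label{e:chi}
\|\mathcal R\|_{L^2(\nu)}^2\le\big(Ee^{4\operatorname{Re}Z\cdot m}\big)^{1/2}\big(Ee^{2Z^*\Gamma Z}\big)^{1/2}=\frac{e^{2|m|^2}}{\sqrt{\det(1-2\Gamma)}}\le\frac{e^{2|m|^2}}{\sqrt{1-2\operatorname{tr}\Gamma}} .
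\end{equation}

\emph{Averaging over the initial configuration.} Write $|m|^2=U_1+U_2$, where $U_1$ collects the sites with $|V_x|\le\rho$ and $U_2$ the others. The Poisson exponential formula gives $\E e^{\lambda V_x}\le e^{\rho\phi^*\lambda^2}$ for $|\lambda|\le1/\phi^*$. Hence
\[
\P(|V_x|\ge y)\le2e^{-y^2/(4\rho\phi^*)}\qquad\text{for }0\le y\le\rho .
\]
It follows that $\E\exp\{V_x^2\mathbf 1_{\{|V_x|\le\rho\}}/(8\rho\phi^*)\}\le3$. Jensen's inequality with the weights $h(x)/H$, together with \eqref{e:M0}, yields
\[
\E e^{4U_1}\le3 .
\]
Also $\E V_x^4\le3(\rho\phi^*)^2+\rho(\phi^*)^3\le4(\rho\phi^*)^2$. By Cauchy--Schwarz, $\E U_2\le3\phi^*He^{-\rho/(8\phi^*)}$, and so
\[
\P(U_2>1/8)\le e^{-\rho\Lambda}.
\]
On $\{U_2\le1/8\}$ we have
\[
\operatorname{tr}\Gamma\le\phi^*\sum_xh(x)(1+V_x/\rho)\le2\phi^*H+\frac{\phi^*}{\rho}U_2\le\frac3{16}.
\]
On this event, \eqref{e:CS} and \eqref{e:chi} give $g_2\le2p^{1/2}e^{U_1}$. By H\"older's inequality,
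\[
\E[g_1g_2]\le e^{-\rho\Lambda}+2p^{1/2}\,(\E g_1)^{3/4}\big(\E e^{4U_1}\big)^{1/4}\le e^{-\rho\Lambda}+3p^{5/4}.
\]
This proves \eqref{e:V}. \qed

\end{document}
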